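# Extremal Transitions in All Genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how Gromov–Witten invariants of all genera change under a Type II extremal transition $Y\searrow X$ of projective threefolds. After a discrete Fourier transform in the extremal variable, the normalized partition functions of $Y$ become regular functions on an affine del Pezzo surface of degree one. The partition functions of $X$ are their values at a singular point. The statement is the same in every degree and is exact in the genus parameter. For a class of Type III transitions over a rational curve, we prove that the normalized partition functions of $Y$ are rational in the extremal variable and specialize at $1$ to those of $X$.

### Notation and convention

- $\Bbbk=\mathbb C((u))$, $q=e^{iu}$ and $[x]=q^{x/2}-q^{-x/2}$.
- $Z^M_\beta(\gamma)=\sum_g\langle\gamma\rangle^\bullet_{g,\beta}\,u^{2g-2+c_1\cdot\beta}$. Domains may be disconnected, but no connected component is contracted. Curve classes are taken modulo torsion.
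- $Z_{\rm con}(z)=\exp\bigl(-\sum_{m\ge1}z^m/m[m]^2\bigr)$ is the contribution of a $(-1,-1)$-curve.
- On a smooth rational surface $S$ we put $\deg\beta=-K_S\cdot\beta$. The ring $\Lambda_S=\Bbbk[[\mathrm{NE}(S)]]$ has maximal ideal $\mathfrak m$. An element is *homogeneous of degree $j$* if all its monomials $Q^\beta$ have $\deg\beta=j$.
- $\sigma(Q^\beta)=q^{\deg\beta}Q^\beta$.
- $Y_S=\mathbb P_S(K_S\oplus\mathcal O)$. Its zero section has normal bundle $K_S$, and its infinity section has normal bundle $-K_S$.

## 0. Introduction

An extremal transition $Y\searrow X$ passes from a smooth projective threefold $Y$ to a projective smoothing $X$ of a crepant contraction $\phi\colon Y\to\bar Y$. When $\phi$ is small (Type I), Li and Ruan [LR] found the transformation law for Gromov–Witten invariants in all genera. One removes the contribution of the contracted curves and sets their Novikov variables equal to $1$. They also raised the problem for divisorial contractions.

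When a divisor is contracted to a point (Type II), Lee, Wang and Wang [LWW] solved the problem in genus zero, by analytic continuation and a regularized limit. Earlier genus zero results are in [Mi, MS]. The case of a divisor contracted to a rational curve (Type III) is left open in [LWW]. We treat every Type II transition, and a class of these Type III transitions, in all genera.

### 0.1. Statement of main results

Let $E$ be the exceptional divisor of $\phi$. Fix $\bar\beta\in H_2(\bar Y)$ and insertions $\gamma=\gamma_1\otimes\dots\otimes\gamma_r$ with $\gamma_i\in H^4(\bar Y)\oplus H^6(\bar Y)$, pulled back to $Y$ and to $X$. Divisor insertions are governed by the divisor equation. Put
$$Z^Y_{\bar\beta}(\gamma)=\sum_{\beta\mapsto\bar\beta}Z^Y_\beta(\gamma)\,Q^{-E\cdot\beta}\in\Bbbk((Q)),\qquad Z^X_{\bar\beta}(\gamma)=\sum_{\beta\mapsto\bar\beta}Z^X_\beta(\gamma)\in\Bbbk .$$
We write $Z^Y_0$ for the series with $\bar\beta=0$ and no insertions.

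A Type II transition has a degree $d=E^3\in\{1,\dots,8\}$ and a local model $Y_d\searrow X_d$ [LWW]. Here $Y_d=Y_S$ for a del Pezzo surface $S$ of degree $d$, with $S=\mathbb P^1\times\mathbb P^1$ if $d=8$. The threefold $X_d$ is a smooth del Pezzo threefold of degree $d$. There are two choices, $X_{6\rm I}$ and $X_{6\rm II}$, when $d=6$. With $E$ denoting the zero section of $Y_d$, set
$$a_n=\sum_bZ^{Y_d}_b(\mathrm{pt}^{\otimes n})\,Q^{-E\cdot b},\qquad a_n^X=\sum_bZ^{X_d}_b(\mathrm{pt}^{\otimes n}).$$

For $Z\in\Bbbk((Q))$ define
$$\mathcal T(Z)=\sum_{k\in\mathbb Z}s^k\,(-Q)^{dk(k-1)/2}\,q^{d(k^3-k)/6}\,Z(q^kQ)\ \in\ \Bbbk[s^{\pm1}]((Q)).\tag{0.1}$$
Let $R_d\subset\Bbbk(s)((Q))$ be the $\Bbbk$-algebra generated by all the series $w_n=\mathcal T(a_n)/\mathcal T(a_0)$.

**Theorem 0.1.** *We have $R_d=\Bbbk[w_1,w_2,w_3]/(F_d)$, where*
$$F_d=w_3^2+(g_1w_2+g_3)\,w_3+g_0w_2^3+g_2w_2^2+g_4w_2+g_6,$$
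*with $g_i\in\Bbbk[w_1]$, $\deg g_i\le i$ and $g_0\ne0$.*

Thus $\mathcal S_d=\operatorname{Spec}R_d$ is the affine part of a sextic in $\mathbb P(1,1,2,3)$, the equation of a del Pezzo surface of degree one. It is defined by the invariants of $Y_d$ alone. Our main result is the following.

**Theorem 0.2.** *Let $Y\searrow X$ be a Type II extremal transition of degree $d$.*

1. *The surface $\mathcal S_d$ has exactly one singular point $o_X$ with $w_1=a_1^X$.*
2. *For all $\bar\beta$ and $\gamma$, the quotient $\mathcal T(Z^Y_{\bar\beta}(\gamma))/\mathcal T(Z^Y_0)$ lies in $R_d$, and*
$$Z^X_{\bar\beta}(\gamma)=\frac{\mathcal T\bigl(Z^Y_{\bar\beta}(\gamma)\bigr)}{\mathcal T\bigl(Z^Y_0\bigr)}\,(o_X).$$

The only input from the smoothing is $a_1^X$, the count of curves of degree one through a general point of $X_d$. It is $60+(2\sin\frac u2)^2$ for $d=1$. It is $12,6,4,3,2,3,1,0$ for $d=2,3,4,5,6{\rm I},6{\rm II},7,8$. In particular, the two smoothings in degree $6$ give two singular points of one surface.

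Now suppose that $\phi$ contracts a smooth conic bundle $E$, with $N$ singular fibres, to a curve $C\cong\mathbb P^1$. We call the transition *of double point type* if a base change and a blow-up along $C$ turn the smoothing into a semistable degeneration $X\rightsquigarrow Y\cup_EV$. Here $V$ is required to be a smooth quadric bundle over $C$ with relative hyperplane section $E$. An example is a general smoothing of a general quintic threefold that is double along a line. There $N=9$, and the base change has degree two.

**Theorem 0.3.** *Let $Y\searrow X$ be such a Type III transition of double point type. Assume that $K_Y|_E$ is trivial and $N\ge3$. Then $Z^Y_{\bar\beta}(\gamma)/Z^Y_0$ lies in $\Bbbk(Q)$, is regular at $Q=1$, and*
$$Z^X_{\bar\beta}(\gamma)=\frac{Z^Y_{\bar\beta}(\gamma)}{Z^Y_0}\bigg|_{Q=1}.$$

The evaluation is made over $\Bbbk$, before expanding in $u$. We make no claim about Type III transitions outside these hypotheses.

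### 0.2. Outline of the paper

*Reduction to local models.* As in [LR, LWW], the degeneration formula reduces everything to point insertions on the local models (§1). This leaves the infinitely many series $a_n^X$ unknown. The main task is to show that $w_n\mapsto a_n^X$ is a ring homomorphism and to identify it.

*Quadratic relations.* We degenerate $S$ to a toric surface, whose anticanonical class need not be nef. The topological vertex then gives a Cauchy determinant, and hence a Giambelli identity (§2). It yields infinite quadratic relations among the $\mathcal T(a_n)$. A pole order argument shows that they are finite (§3).

*The singular point.* An explicit conifold transition of $Y_S$ maps a quadric cone into the surface, injectively on the tangent space at the vertex (§4). The vertex formula also gives Theorem 0.3 (§5).

Several ingredients are borrowed.

- The transform (0.1) is the dual partition function of [NO]. Its fermionic nature goes back to [NO, ADKMV].
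- Its link with $q$-Painlevé equations [BS, BGT], together with Sakai's surfaces [Sa], suggested Theorem 0.1.
- Point insertions on $Y_S$ are the Wilson loops of [KKK, HLW, HKKW]. For Hirota equations involving Wilson loops see [GM].
- Lemma 2.3 is an instance of Giambelli compatibility [BOS].
- The reading of transitions as Higgs mechanisms is found in [MoS, CM]. For Type III it is found in [BKKM], with genus zero examples.

## 1. Geometry of the local models

### 1.1. Degeneration

An *index two pair* $(V,S)$ is a smooth projective threefold $V$ with a smooth rational surface $S$ such that $-K_V=2S$. Then $N_{S/V}=-K_S$. Put
$$A_n(V)=\sum_{S\cdot b=n}Z^V_b(\mathrm{pt}^{\otimes n})\,Q^b .$$

The basic example is $Y_S$ with its infinity section. A class $b$ on $Y_S$ is determined by $n$ and its projection $\beta$ to $S$, and $-E\cdot b=\deg\beta-n$. We write $A_n\in\Lambda_S$ for $A_n(Y_S)$ with $Q^b$ replaced by $Q^\beta$. A fibre through a point contributes $1$ in our normalization [Pa], so $A_n\equiv1$ modulo $\mathfrak m$.

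**Lemma 1.1.** *Let a threefold $M$ contain $S$ with normal bundle $K_S$. Let $M_V$ degenerate to $M\cup_SV$, where $(V,S)$ is an index two pair, and let the insertions $\gamma$ vanish on $V$. Then*
$$\sum_\beta Z^{M_V}_\beta(\gamma)Q^\beta=\sum_{n\ge0}c_n\,A_n(V),$$
*where classes are recorded on $M\cup_SV$. Each $c_n$ is a series in effective classes $\beta'$ of $M$ with $S\cdot\beta'=n$, and it does not depend on $V$.*

*This holds for projective and for symplectic degenerations. It also holds when $M$ is a quasi-projective toric Calabi–Yau threefold, $V=Y_S$, and invariants are defined by localization for the Calabi–Yau torus.*

*Proof.* In the degeneration formula [LR, Li], $V$ contributes relative invariants with a contact partition $\mu$ and no interior insertions. The virtual dimension is $|\mu|+\ell(\mu)$, while the relative insertions have degree at most $2\ell(\mu)$. So only $\mu=(1^n)$ with point conditions contributes. Call the resulting series $W_n(V)$. The left side is then a combination of the $W_n(V)$ with coefficients of the stated kind.

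In the toric case the fixed loci are compact, so the formula holds equivariantly. Since $V$ is compact, its integrals of too low degree vanish, and those of the right degree are non-equivariant. The contributions of $M$ are rational functions of the torus weights, which we specialize to generic numbers.

Now deform $V$ to the normal cone of $S$, and put the $n$ points on the bundle. The same count gives $A_n(V)=\sum_kC_{nk}W_k(V)$. Here $C_{nk}\in\Lambda_S$ is homogeneous of degree $n-k$ and independent of $V$. Modulo $\mathfrak m$ the matrix $C$ is diagonal, and it is invertible because $A_n\equiv1$. A geometric series therefore inverts $C$, preserving homogeneity. Substituting for the $W_k(V)$ proves the lemma. ∎

### 1.2. Flops, small transitions and blow-ups

We use three facts about connected invariants of smooth projective threefolds, in all genera and with point insertions.

**(F)** A flop preserves the invariants of all classes other than multiples of flopped curves [LR, Theorem A].

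**(S)** Under a small transition, the invariant of the smoothing in a nonzero class is the sum of the invariants of its preimages [LR, Theorem B].

The sum in (S) is finite uniformly in the genus. Indeed, by (F) a contributing class is effective on both the threefold and the opposite small resolution. For disconnected series, (S) says that one divides by the contribution of the contracted classes and then pushes classes forward.

**(B)** Let $\tilde M$ be the blow-up of $M$ at a point, with exceptional plane $D$. The invariants of $\tilde M$ in class $b$ vanish if $D\cdot b<0$. They equal those of $M$ if $D\cdot b=0$ (cf. [Hu]).

To see (B), degenerate $\tilde M$ to $\tilde M\cup_D\mathrm{Bl}_{\rm pt}\mathbb P^3$. The second component has virtual dimension $3|\mu|+\ell(\mu)-2D\cdot b$ and insertions of degree at most $2\ell(\mu)$. For $D\cdot b\le0$ this forces $\mu=\varnothing$ and $D\cdot b=0$. The degeneration of $M$ to $\tilde M\cup_D\mathbb P^3$ gives the same relative invariant.

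### 1.3. A conifold transition of $Y_S$

Let $e,e'$ be disjoint $(-1)$-curves on $S$. Let $\pi\colon S\to\bar S$ contract them to two points, with ideal sheaf $I$. The space $\operatorname{Ext}^1(I(-K_{\bar S}),\mathcal O)=H^1(I)^\vee$ is one-dimensional. Its generator is nontrivial at both points, by the Cayley–Bacharach criterion for the system $|\mathcal O|$. So it defines a vector bundle
$$0\to\mathcal O\to\mathcal E\to I(-K_{\bar S})\to0 .$$
The threefold $V_{e,e'}=\mathbb P(\mathcal E)$ contains $S=\mathbb P(I(-K_{\bar S}))$ as a tautological divisor, and this is an index two pair. Such bundles also appear in [JP]. A curve class on $V_{e,e'}$ is determined by its intersection with $S$ and its projection to $\bar S$.

**Proposition 1.2.**

1. *$V_{e,e'}\setminus S$ contains no complete surface.*
2. *The series $\hat A_n=A_n/Z_{\rm con}(Q^e)Z_{\rm con}(Q^{e'})$ has finitely many terms over each class of $\bar S$. Its part over the zero class is $1$.*
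3. *$A_n(V_{e,e'})$ is obtained from $\hat A_n$ by setting $Q^e=Q^{e'}=1$.*

*Proof.* Multiply the extension class by $\varepsilon$. Near either point, the resulting family is
$$\{x_1y_2-x_2y_1=\varepsilon y_0\}\subset\mathbb A^2\times\mathbb P^2,\qquad S=\{y_0=0\}.$$
For $\varepsilon\ne0$, the complement of $S$ is an $\mathbb A^1$-bundle over $\bar S$ minus the two points. A complete surface in it would be finite over its image, and so would surject onto $\bar S$. This proves (1).

For $\varepsilon=0$ we get $\mathbb P(\mathcal O\oplus I(-K_{\bar S}))$, which has two nodes. The threefold $Y_S$ is a small resolution of it, with exceptional curves $e,e'$ in the zero section. Now (S) gives (3) and the finiteness in (2). A connected curve projecting into $e\cup e'$ misses a general point, which gives the rest of (2). ∎

**Proposition 1.3.** *Let $X_d$ be a smooth del Pezzo threefold of degree $d\le7$. There are a del Pezzo surface $S$ of degree $d$ and curves $e,e'$ with the following property. Contracting the $S$-trivial curves of $V_{e,e'}$ is a small contraction, possibly trivial, and the result smooths to a deformation of $X_d$.*

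*Proof.* For any choice of $e,e'$, the divisor $S$ is nef and big, since $S|_S=-K_S$ is ample. Its multiples contract exactly the curves disjoint from $S$. By Proposition 1.2(1) the contraction is small. The image is a Gorenstein terminal Fano threefold, and such threefolds are smoothable [Na]. The class $S$ extends, so the smoothing is a del Pezzo threefold of degree $d$. For $d\ne6$ these form one deformation class [IP, Theorem 3.3.1].

Let $d=6$. If $\bar S=\mathbb P^1\times\mathbb P^1$, then $\mathcal E=\mathcal O(1,1)^{\oplus2}$ and $V_{e,e'}=(\mathbb P^1)^3=X_{6\rm II}$. If $\bar S=\mathbb F_1$, the extension splits over the $(-1)$-curve of $\bar S$. This produces an $S$-trivial curve. So the smoothing has $b_2\le2$ and is $X_{6\rm I}$. ∎

**Proposition 1.4.** *Let $S\to\mathbb P^1$ be a smooth conic bundle with $N\ge3$ singular fibres, and let $e,e'$ be components of two different singular fibres. Let $V$ be a smooth quadric bundle with relative hyperplane section $S$, such that $N_{S/V}=-K_S$. Then $(V,S)$ is an index two pair.*

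*Contracting the $S$-trivial curves in the fibres of $V_{e,e'}\to\mathbb P^1$ is a small contraction. The result smooths to a deformation of $V$, compatibly with $S$ and with the map to $\mathbb P^1$.*

*Proof.* The class $K_V+2S$ is pulled back from $\mathbb P^1$ and is trivial on $S$, so it vanishes.

On $V_{e,e'}$ the system $|S|$ is relatively base point free, because relative sections of $-K_S$ lift. It maps $V_{e,e'}$ birationally onto a quadric bundle $\bar V$ with hyperplane section $S$. The contracted curves are the vertical curves disjoint from $S$. By Proposition 1.2(1) they are finite in number, so the general fibre of $\bar V$ is smooth. Also $\bar V$ is smooth along $S$. Hence $\bar V$ has isolated singularities, and the contraction is small.

It remains to connect $\bar V$ to $V$. Write the relative anticanonical model of $S$ as the isotropic lines of a symmetric form $B\colon\operatorname{Sym}^2\mathcal F\to L$. Adjunction gives $\deg\mathcal F=\deg L-2$. The discriminant gives $3\deg L-2\deg\mathcal F=N$. So $\deg L=N-4$ and $H^1(L)=0$.

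Each of $V,\bar V$ is given by an extension $0\to\mathcal F\to\mathcal G\to\mathcal O\to0$ and an extension of $B$ to $\mathcal G$. Choose lifts $v_0,v_1$ of $1$ over the standard affine cover of $\mathbb P^1$. The data are then $\zeta=v_1-v_0$, $b_i=B(v_i,\cdot)|_{\mathcal F}$ and $c_i=B(v_i,v_i)$, subject only to
$$b_1-b_0=B(\zeta,\cdot),\qquad c_1-c_0=2b_0(\zeta)+B(\zeta,\zeta).$$
The first equation is linear, so we can interpolate $(\zeta,b_0,b_1)$ linearly between $V$ and $\bar V$. Since $H^1(L)=0$, the second can be solved polynomially in the parameter, with prescribed solutions at the two ends. We get a family of quadric bundles over $\mathbb A^1$ containing $V$ and $\bar V$. Its general member is smooth because $V$ is. ∎

## 2. The toric model

### 2.1. The vertex formula

For $N\ge0$, let $S^{\rm t}$ be the toric surface with rays $(0,\pm1)$, $(-1,0)$ and $(1,j)$ for $0\le j\le N$. It is $\mathbb P^1\times\mathbb P^1$ blown up $N$ times, with exceptional classes $e_i$ and fibre class $f$. The sections $C_1,C_2$ belong to the rays $(0,1),(0,-1)$. They have self-intersections $n_1=-N$ and $n_2=0$, and
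$$-K=C_1+C_2+2f,\qquad \deg C_\alpha=n_\alpha+2,\qquad \deg e_i=1,\qquad \deg f=2 .$$
In this section $A_n$, $\Lambda$ and $\mathfrak m$ refer to $S^{\rm t}$.

To the planar diagram of the total space of $K_{S^{\rm t}}$ add the triangles with vertices $(0,1)$, $(1,N+j-1)$, $(1,N+j)$, for $1\le j\le N'$. The resulting toric Calabi–Yau threefold $M$ is open in an iterated point blow-up of $Y_{S^{\rm t}}$. Its effective classes are generated by $\mathrm{NE}(S^{\rm t})$, a class $x_1$, and differences $x_{j+1}-x_j$. Here $S^{\rm t}\cdot x_j=1$ for all $j$.

For a partition $\lambda$, write $c(\square)$ and $h(\square)$ for contents and hook lengths. Put $c(\lambda)=\sum c(\square)$ and
$$\chi_m(\lambda)=\frac1{[m]}+[m]\sum_{\square\in\lambda}q^{mc(\square)}\qquad(m\neq0).$$
For a pair $(\lambda_1,\lambda_2)=(\lambda,\mu)$ define $\mathsf p_m=-\chi_{-m}(\lambda)+Q^{mf}\chi_m(\mu)$ and
$$\begin{aligned}\omega(\lambda,\mu)={}&\prod_{\alpha=1,2}\frac{\bigl((-1)^{n_\alpha}Q^{C_\alpha}\bigr)^{|\lambda_\alpha|}\,q^{(n_\alpha+1)c(\lambda_\alpha)}}{\prod_{\square\in\lambda_\alpha}[h(\square)]^2}\\&\times\exp\sum_{m\ge1}\frac1m\Bigl(2Q^{mf}\chi_m(\lambda)\chi_m(\mu)-\sum_{i=1}^N\frac{Q^{me_i}\chi_m(\lambda)+Q^{m(f-e_i)}\chi_m(\mu)}{[m]}\Bigr).\end{aligned}\tag{2.1}$$

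The topological vertex computes the partition function of $M$ [AKMV, LLLZ, MOOP]. The diagram of $M$ consists of two strips glued along $C_1$ and $C_2$. The strip rules of [IK, §2.2] therefore give
$$Z^M=Z_{\rm ex}\sum_{\lambda,\mu}\omega(\lambda,\mu)\exp\Bigl(-\sum_{m\ge1}\frac{\mathsf p_m}{m[m]}\sum_jQ^{mx_j}\Bigr).\tag{2.2}$$
The factor $Z_{\rm ex}$ comes from the pairs of vertices that carry no partition. It is a unit, and it involves only the classes $e_i-e_j$, $x_j+e_i$ and $x_j-x_i$. All of these have zero intersection with $S^{\rm t}$.

Let $s_\nu[\mathsf p]$ be the Schur function evaluated at the power sums $\mathsf p_m$, and put
$$\Phi_\nu=\sum_{\lambda,\mu}\omega(\lambda,\mu)\,s_\nu[\mathsf p]\in\Lambda .$$

**Proposition 2.1.** *We have $\Phi_\nu=\sum_nc_{\nu,n}A_n$, where $c_{\nu,n}\in\Lambda$ is homogeneous of degree $|\nu|-n$. The constant term of $c_{\nu,|\nu|}$ is nonzero.*

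*Proof.* Apply Lemma 1.1 to the deformation of $M$ to the normal cone of $S^{\rm t}$, and absorb $Z_{\rm ex}^{-1}$ into the $c_n$.

By the Cauchy identity, $Z^M/Z_{\rm ex}=\sum_\nu\Phi_\nu\,s_\nu[\mathsf p']$ with $\mathsf p'_m=-\sum_jQ^{mx_j}/[m]$. For $N'\ge r$, the polynomials $s_\nu[\mathsf p']$ with $|\nu|=r$ are linearly independent. Comparing terms of degree $r$ in the $Q^{x_j}$ gives the expansion. Homogeneity is the condition $S^{\rm t}\cdot\beta'=n$.

Modulo $\mathfrak m$, only $\lambda=\mu=\varnothing$ contributes, and $\mathsf p_m\equiv1/[m]$. So $c_{\nu,|\nu|}\equiv q^{c(\nu)/2}\prod_{\square\in\nu}[h(\square)]^{-1}\ne0$. ∎

### 2.2. The Fourier transform

Put
$$\vartheta_k=\bigl((-1)^NQ^{-K}\bigr)^{k(k-1)/2}q^{(8-N)(k^3-k)/6},\qquad \mathcal T_r(\Phi)=\sum_{k\in\mathbb Z}s^k\vartheta_k\,q^{-kr}\sigma^k(\Phi).$$
Set $\tau_n=\mathcal T_n(A_n)$ and $\Psi_\nu=\mathcal T_{|\nu|}(\Phi_\nu)$. The homogeneity in Proposition 2.1 gives
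$$\Psi_\nu=\sum_nc_{\nu,n}\tau_n.\tag{2.3}$$

The series $\Psi_\nu$ is a sum over triples $(k,\lambda,\mu)$. For $\alpha=1,2$, let $J_\alpha\subset\mathbb Z+\frac12$ be the symmetric difference of $\{(\lambda_\alpha)_i-i+\frac12+k\}_{i\ge1}$ and the set of negative half-integers. Let $\epsilon_j$ be the sign of $j$. With sums over $J_\alpha$, we have
$$\begin{gathered}\sum\epsilon_j=k,\qquad L_\alpha:=\sum\epsilon_jj=|\lambda_\alpha|+\tfrac{k^2}2,\qquad \sum\epsilon_j\tfrac{j^2}2=c(\lambda_\alpha)+k|\lambda_\alpha|+\tfrac{k^3}6-\tfrac k{24},\\ q^{mk}\chi_m(\lambda_\alpha)=\tfrac1{[m]}+\sum\epsilon_jq^{mj}.\end{gathered}\tag{2.4}$$

Attach to $j\in J_1$ the point $q^{-j}$ with sign $-\epsilon_j$. Attach to $j\in J_2$ the point $Q^fq^j$ with sign $\epsilon_j$. Let $I^+$ and $I^-$ be the sets of points of each sign. Triples then correspond to pairs $(I^+,I^-)$ of finite subsets of two fixed countable sets, with $|I^+|=|I^-|$. Moreover
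$$q^{-km}\sigma^k\mathsf p_m=\frac{1+Q^{mf}}{[m]}+\sum_{y\in I^+}y^m-\sum_{y\in I^-}y^m.\tag{2.5}$$
Let $\Delta=\det\bigl(\frac1{y-y'}\bigr)_{y\in I^+,\,y'\in I^-}$.

**Lemma 2.2.** *There is a function $\varrho$ of one point such that*
$$s^k\vartheta_k\,\sigma^k\omega(\lambda,\mu)=\omega(\varnothing,\varnothing)\,\Delta^2\prod_{y\in I^+\cup I^-}\varrho(y).$$

*Proof.* Write $\sim$ for equality up to a factor of the form $\prod\varrho(y)$. By (2.4), the $k$-th power of any constant is $\sim1$. Put
$$D_\alpha=\prod_{j<j'\in J_\alpha}[j-j']^{2\epsilon_j\epsilon_{j'}},\qquad D_{12}=\prod_{j\in J_1,\ j'\in J_2}(1-Q^fq^{j+j'})^{-2\epsilon_j\epsilon_{j'}}.$$
We treat the factors of (2.1) in turn.

(a) The hook formula in Frobenius form, valid for every $k$, reads
$$\prod_{\square\in\lambda_\alpha}[h(\square)]^{-2}=D_\alpha\prod_{j\in J_\alpha}\bigl([\,|j|-\tfrac12\,]!\bigr)^{-2}\sim D_\alpha .$$

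(b) In the exponential, $\sigma^k$ replaces each $\chi_m$ by $q^{mk}\chi_m$. By (2.4), the result divided by $\omega(\varnothing,\varnothing)$ is $\sim D_{12}$.

(c) Since $\deg C_\alpha=n_\alpha+2$, the first line of (2.4) gives
$$\sigma^k\Bigl(\bigl((-1)^{n_\alpha}Q^{C_\alpha}\bigr)^{|\lambda_\alpha|}q^{(n_\alpha+1)c(\lambda_\alpha)}\Bigr)\sim\bigl((-1)^{n_\alpha}Q^{C_\alpha}\bigr)^{-k(k-1)/2}q^{kL_\alpha-(n_\alpha+4)k^3/6}.$$

By Cauchy's formula, $\Delta^2$ is the product over pairs of points of $(y-y')^{\pm2}$, the sign being the product of the two signs. Within $J_\alpha$ we have
$$\sum_{j<j'}\epsilon_j\epsilon_{j'}(j+j')=kL_\alpha-\sum j,\qquad 2\sum_{j<j'}\epsilon_j\epsilon_{j'}=k^2-|J_\alpha|.$$
So the pairs within $J_1$ contribute $\sim D_1q^{-kL_1}$, and those within $J_2$ contribute $\sim D_2q^{kL_2}Q^{k(k-1)f}$. The mixed pairs contribute $D_{12}q^{2kL_1}$. Hence
$$\Delta^2\sim D_1D_2D_{12}\,Q^{k(k-1)f}q^{k(L_1+L_2)} .$$
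Now use $n_1+n_2=-N$ and $C_1+C_2+2f=-K$. We obtain $\sigma^k\omega(\lambda,\mu)/\omega(\varnothing,\varnothing)\sim\Delta^2/\vartheta_k$, as required. ∎

**Lemma 2.3.** *In Frobenius notation, for $a,b\ge1$,*
$$\Psi_{(a|0)}\Psi_{(0|b)}=\Psi_{(a|b)}\Psi_{(0|0)}-\Psi_\varnothing\Psi_{(a,0|b,0)} .$$

*Proof.* The sums converge $\mathfrak m$-adically, so we may restrict $I^\pm$ to subsets of two finite sets of points. Write $\langle\,\cdot\,\rangle$ for the sum over $(I^+,I^-)$ with weight $\Delta^2\prod\varrho(y)$.

Let $G(z)=\exp\sum_m(q^{-km}\sigma^k\mathsf p_m)z^{-m}/m$. By (2.5),
$$G(z)=G_0(z)\,\frac{\prod_{I^-}(z-y)}{\prod_{I^+}(z-y)},$$
with $G_0$ independent of the configuration. Put $\mathcal K(z,z')=G(z')/\bigl(G(z)(z-z')\bigr)$. We claim that
$$\langle1\rangle\,\bigl\langle\det\mathcal K(z_i,z'_j)\bigr\rangle=\det\bigl\langle\mathcal K(z_i,z'_j)\bigr\rangle,\qquad 1\le i,j\le2.\tag{2.6}$$

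The factor $G_0$ affects both sides equally, so we drop it. For $l=0,1,2$, Cauchy's formula shows that $\Delta\cdot\det\mathcal K(z_i,z'_j)_{i,j\le l}$ is the Cauchy determinant with rows $I^+\cup\{z_i\}$ and columns $I^-\cup\{z'_j\}$. Expansion in principal minors then gives
$$\bigl\langle\det\mathcal K(z_i,z'_j)_{i,j\le l}\bigr\rangle=\det\begin{pmatrix}1&\mathsf C_{+-}&\mathsf C_{+z'}\\-\varrho\,\mathsf C_{+-}^{\,\rm T}\varrho&1&0\\0&\mathsf C_{z-}&\mathsf C_{zz'}\end{pmatrix}.$$
Here each $\mathsf C$ is the matrix $1/(y-y')$ on the indicated sets, and $\varrho$ is diagonal. The Desnanot–Jacobi identity for the last two rows and columns is (2.6).

Finally, by [Ma, I.3, Example 9],
$$\mathcal K(z,z')=\frac1{z-z'}+\sum_{a,b\ge0}(-1)^bs_{(a|b)}\,z^{-b-1}z'^{\,-a-1},\qquad s_{(a,0|b,0)}=s_{(a|b)}s_{(0|0)}-s_{(a|0)}s_{(0|b)}.$$
The terms of (2.6) containing some $1/(z_i-z'_j)$ cancel. Comparing coefficients in the rest proves the lemma. ∎

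## 3. The surface $\mathcal S_d$

Let $S$ be the del Pezzo surface underlying $Y_d$. It is a deformation of $S^{\rm t}$ with $N=8-d$. The series $A_n$ and $\tau_n$ agree for the two surfaces. They are therefore supported on $\mathrm{NE}(S)\subset\mathrm{NE}(S^{\rm t})$, where nonzero classes have positive degree. The part of $\tau_n$ of degree zero is
$$\theta_n=1+sq^{-n}.$$
For $m\ge2$, the products $\theta_0\theta_m$ and $\theta_1\theta_{m-1}$ are linearly independent, since only the second vanishes at $s=-q$.

### 3.1. Quadratic relations

**Proposition 3.1.** *Let $i,j\ge2$ and $r=i+j$. There are unique polynomials $\xi_m,\eta_m\in\Bbbk[\mathrm{NE}(S)]$, homogeneous of degree $r-m$ and with $\eta_0=\eta_1=0$, such that*
$$\tau_i\tau_j=\sum_{m=0}^r\bigl(\xi_m\,\tau_0\tau_m+\eta_m\,\tau_1\tau_{m-1}\bigr).\tag{3.1}$$
*The constant $\xi_r$ is nonzero.*

*Proof.* *Step 1: an infinite relation.* Work over $\Lambda_{S^{\rm t}}$. Insert (2.3) into Lemma 2.3 with $(a,b)=(i-1,j-1)$. By Proposition 2.1 we get
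$$\tau_i\tau_j\in\Bbbk\,\tau_0\tau_r+\Bbbk\,\tau_1\tau_{r-1}+\sum_{i',j'}c_{i'j'}\tau_{i'}\tau_{j'},$$
where $c_{i'j'}\in\mathfrak m$ is homogeneous of degree $r-i'-j'$. Substitute the analogous expressions for all terms with $i',j'\ge2$, and repeat. The process converges $\mathfrak m$-adically. It yields (3.1) with $m$ running over all non-negative integers, and with $\xi_m,\eta_m\in\Lambda_{S^{\rm t}}$ homogeneous of degree $r-m$.

*Step 2: the tail vanishes.* Suppose that some $\xi_m$ or $\eta_m$ with $m>r$ is nonzero. Among the classes occurring in these coefficients, choose $\beta$ with the smallest intersection with a fixed ample class of $S^{\rm t}$. It occurs only for $m=r-\deg\beta$, and $\deg\beta<0$.

By minimality, the coefficient of $Q^\beta$ in the part $m>r$ of the sum is a nontrivial combination of $\theta_0\theta_m$ and $\theta_1\theta_{m-1}$. So it is nonzero. But $\tau_i\tau_j$ and the part $m\le r$ contain no monomial of negative degree. This is a contradiction.

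*Step 3: the coefficients are polynomials.* Compare the parts of degree $l=0,1,\dots,r$ in (3.1). The part of degree $l$ determines $\xi_{r-l}$ and $\eta_{r-l}$ from the earlier coefficients, by the independence noted above. Since $\mathrm{NE}(S)$ has finitely many classes in each degree, they lie in $\Bbbk[\mathrm{NE}(S)]$.

The same comparison shows that a homogeneous sum of the form on the right of (3.1) vanishes only if all its coefficients do. This gives uniqueness. Setting $s=-q$ in degree zero gives $\xi_r=\theta_i\theta_j/\theta_0\theta_r\ne0$. ∎

Dividing by $\tau_0^2$, we see that $v_n=\tau_n/\tau_0$ satisfies $v_0=1$ and
$$v_iv_j=\sum_{m=0}^{i+j}(\xi_mv_m+\eta_mv_1v_{m-1}),\qquad i,j\ge2.\tag{3.2}$$
These relations are homogeneous if $v_n$ is given degree $n$.

The relations with $(i,j)=(2,n-2)$ successively give $v_n=P_n(v_1,v_2,v_3)$ for $n\ge4$, with $P_n$ homogeneous of degree $n$. The polynomials $P_4$ and $P_5$ are at most linear in $v_3$ by degree. Hence so is $P_6$. The relation with $(i,j)=(3,3)$ then becomes
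$$F(v_1,v_2,v_3)=0,$$
where $F$ is homogeneous of degree $6$ and monic of degree two in $v_3$. The coefficients of $F$ and $P_n$ lie in $\Bbbk[\mathrm{NE}(S)]$. *Every* solution of (3.2), in any algebra over this ring, satisfies these equations.

### 3.2. Proof of Theorem 0.1

Specialize $Q^\beta\mapsto Q^{\deg\beta}$. Then $A_n$ becomes $Q^na_n$ and $\tau_n$ becomes $Q^n\mathcal T(a_n)$. By homogeneity, the $w_n$ satisfy (3.2) with all $Q^\beta$ in the coefficients set equal to $1$. Let $F_d$ be the corresponding specialization of $F$. Then $R_d$ is a quotient of $\Bbbk[w_1,w_2,w_3]/(F_d)$.

The latter ring is spanned by the monomials $w_1^aw_2^bw_3^c$ with $c\le1$. The leading term of $w_n$ is $Q^{-n}\theta_n/\theta_0$. So such a monomial has a pole of order $a+2b+3c$ in $Q$, and its leading coefficient vanishes to order exactly $a$ at $s=-q$. These two numbers determine the monomial. Hence the monomials are linearly independent in $R_d$, and $R_d=\Bbbk[w_1,w_2,w_3]/(F_d)$.

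The shape of $F_d$ follows from its degree. The coefficient of $Q^{-6}$ in $F_d(w)=0$, evaluated at $s=-q$, shows that $g_0\ne0$. ∎

It follows that any solution $(v_n)$ in $\Bbbk$ of the specialized relations (3.2) defines a point of $\mathcal S_d$ at which $w_n=v_n$ for all $n$.

## 4. The singular point and the global formula

### 4.1. A quadric cone in the surface

The identity $Z_{\rm con}(qz)Z_{\rm con}(z/q)=(1-z)Z_{\rm con}(z)^2$ gives
$$Z_{\rm con}(q^kz)=Z_{\rm con}(z)\Bigl(\frac{Z_{\rm con}(qz)}{Z_{\rm con}(z)}\Bigr)^k\varpi_k(z).\tag{4.1}$$
Here $\varpi_k=\prod_{0<j<k}(1-q^jz)^{k-j}$ for $k\ge0$, and $\varpi_k=\prod_{k<j\le0}(1-q^jz)^{j-k}$ for $k\le0$.

Let $e$ be a $(-1)$-curve. We may divide all $\tau_n$ by $Z_{\rm con}(Q^e)$ and rescale $s$ to absorb the $k$-th power in (4.1). This preserves the relations (3.1). Its effect is to replace $A_n$ by $A_n/Z_{\rm con}(Q^e)$ and $\vartheta_k$ by $\vartheta_k\varpi_k(Q^e)$.

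**Proposition 4.1.** *Let $e,e'$ be disjoint $(-1)$-curves on the del Pezzo surface $S$, and let $V=V_{e,e'}$. Push the coefficients of (3.2) and $F$ forward along $H_2(S)\to H_2(V)$. Then $v_n=A_n(V)/A_0(V)$ solves (3.2), and all three partial derivatives of $F$ vanish at $(v_1,v_2,v_3)$.*

*Proof.* By homogeneity we may record classes of $V$ by their projection to $\bar S$ alone. Apply the operation above to $e$ and to $e'$. By Proposition 1.2(2) we may then specialize
$$Q^\beta\mapsto z^{\deg\beta}Q^{\pi_*\beta},$$
which sends $Q^e$ and $Q^{e'}$ to $z$. We obtain series
$$\hat\tau_n=\sum_ks^k\vartheta_k\,\varpi_k(z)^2q^{-kn}\sigma^k\hat A_n\ \in\ \Bbbk[z^{\pm1},s^{\pm1}][[\mathrm{NE}(\bar S)]].$$
The series $z^{-n}\hat\tau_n$ satisfy (3.1) with the pushed-forward coefficients. These coefficients involve neither $z$ nor $s$.

For $k<0$, the polynomial $\varpi_k$ is divisible by $(1-z)^{|k|}$. So, with $s'=(1-z)^2/s$, all coefficients of $\hat\tau_n$ lie in the subring
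$$\mathcal B=\Bbbk[z^{\pm1},s,s']/\bigl(ss'-(1-z)^2\bigr).$$
Let $\mathfrak n=(1-z,s,s')$. Then $\mathcal B/\mathfrak n^2$ has basis $1,\,1-z,\,s,\,s'$. Modulo $\mathfrak n^2$,
$$\hat\tau_n=\hat A_n+s\,q^{-n}\sigma\hat A_n+s'\vartheta_{-1}q^n\sigma^{-1}\hat A_n .$$
Thus $\hat\tau_0$ is a unit, and $z^{-n}\hat\tau_n/\hat\tau_0$ solves (3.2) over $(\mathcal B/\mathfrak n^2)[[\mathrm{NE}(\bar S)]]$. Its reduction modulo $\mathfrak n$ is $v_n$, by Proposition 1.2(3). This proves the first claim.

For $n=1,2,3$, the coefficients of $1-z$, $s$ and $s'$ form three vectors, each annihilated by the gradient of $F$ at $v$. Divide the third vector by the monomial $\vartheta_{-1}$. By Proposition 1.2(2), the constant terms of the three vectors are
$$(n)_{n},\qquad(q^{-n}-1)_n,\qquad(q^n-1)_n .$$
These are linearly independent. Indeed, a combination that vanishes for $n=1,2,3$ also vanishes for $n=0$. It satisfies a linear recurrence of order four, so it vanishes identically.

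Since $\Lambda_{\bar S}$ is a domain, the gradient is zero. ∎

**Theorem 4.2.** *For every smooth del Pezzo threefold $X_d$, the assignment $w_n\mapsto a_n^X$ defines a point of $\mathcal S_d$, and this point is singular.*

*Proof.* Let $d\le7$, and choose $e,e'$ as in Proposition 1.3. The series $A_0(V)$ is the contribution of the contracted classes. By (S), each $A_n(V)/A_0(V)$ is a finite sum, and it becomes $a_n^X$ when all $Q^b$ are set equal to $1$. Specializing Proposition 4.1 proves the theorem in this case.

Let $d=8$, so that $S=\mathbb P^1\times\mathbb P^1$ and $X_8=\mathbb P^3$. Let $S'$ be the blow-up of $S$ at a point, with exceptional curve $e_0$, and put $x=Q^{-e_0}$.

Blow up $Y_S$ at the corresponding point of the infinity section, and flop the proper transform of the fibre. The result is $Y_{S'}$ (cf. [LLW]), and the exceptional plane becomes the preimage of $e_0$. By (F) and (B), the series $A_n(Y_{S'})/Z_{\rm con}(Q^{e_0})$ lies in $\Bbbk[x][[\mathrm{NE}(S)]]$ and reduces to $A_n(Y_S)$ at $x=0$.

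The leading term of $\varpi_k(z)$ is $(-z)^{k(k-1)/2}q^{(k^3-k)/6}$. So $\vartheta^{S'}_k\varpi_k(Q^{e_0})$ is a polynomial in $x$ with constant term $\vartheta^S_k$. After the operation of §4.1 for $e_0$, the series $\tau_n$ of $S'$ therefore reduce at $x=0$ to those of $S$.

The coefficients of (3.1) for $S'$ contain no negative power of $x$. Otherwise their lowest-order part would be a nontrivial vanishing sum of the kind excluded in Step 3 of Proposition 3.1. Hence (3.2) and $F$ for $S'$ reduce at $x=0$ to (3.2) and $F$ for $S$.

Now apply Proposition 4.1 to the other two $(-1)$-curves of $S'$. Then $\bar S=\mathbb P^2$, $\mathcal E=\mathcal O(1)\oplus\mathcal O(2)$ and $V=\mathrm{Bl}_{\rm pt}\mathbb P^3$. The exceptional plane $D$ of $V$ meets $S'$ in $e_0$. Specialize $Q^b\mapsto x^{D\cdot b}$. By (B), $A_n(V)$ becomes a polynomial in $x$ with constant term $a_n^X$. Setting $x=0$ completes the proof. ∎

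### 4.2. Proof of Theorem 0.2

The curve $\{w_1=a_1^X\}\subset\mathcal S_d$ is a Weierstrass cubic, so it has at most one singular point. Every singular point of $\mathcal S_d$ on this curve is a singular point of the curve. Together with Theorem 4.2 this proves (1), and it shows that $w_n(o_X)=a_n^X$ for all $n$.

By [LWW, Theorem 4.1], there is a symplectic deformation $Y'$ of $Y$ in which $E$ becomes a smooth del Pezzo surface $S$ of degree $d$. There are also symplectic degenerations
$$Y'\rightsquigarrow Y'\cup_SY_d,\qquad X\rightsquigarrow Y'\cup_SX_d .$$
The insertions come from $\bar Y$, so they vanish on $Y_d$ and on $X_d$. Lemma 1.1 gives
$$Z^Y_{\bar\beta}(\gamma)=\sum_nc_n\,a_n,\qquad Z^X_{\bar\beta}(\gamma)=\sum_nc_n\,a_n^X,$$
with the same $c_n\in\Bbbk$. The sums are finite, because positivity of area bounds $E\cdot\beta'$ from above for classes $\beta'$ over $\bar\beta$. A nonzero effective class over $0$ has $E\cdot\beta'<0$, so $Z_0^Y=a_0$.

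The transform $\mathcal T$ is $\Bbbk$-linear. Therefore $\mathcal T(Z^Y_{\bar\beta}(\gamma))/\mathcal T(Z^Y_0)=\sum c_nw_n$. This lies in $R_d$, and its value at $o_X$ is $Z^X_{\bar\beta}(\gamma)$. ∎

**Example 4.3.** Let $d=8$ and $t=(2\sin\frac u2)^2$. The connected series of $Y_8$ with one, two and three points begin
$$Q^{-1}+2Q+3Q^3+10Q^5,\qquad -t(2Q^2+8Q^4),\qquad t^2(Q+6Q^3).$$
Put $\kappa_1=w_1$, $\kappa_2=w_2-w_1^2$ and $\kappa_3=w_3-3w_1w_2+2w_1^3$. Matching the non-positive powers of $Q$ gives
$$F_8=\kappa_3^2+t\,\kappa_1\kappa_2\kappa_3+t\,\kappa_1^2\kappa_2^2+(4-t)\,\kappa_2(\kappa_2-t)^2 .$$
The only singular point is $\kappa_1=\kappa_3=0$, $\kappa_2=t$. The value $t$ is the all-genus contribution of the line through two points of $\mathbb P^3$.

Now rescale $\kappa_2=tx$ and $\kappa_3=t^{3/2}y$, and let $t\to0$. We get $y^2+\kappa_1^2x^2+4x(x-1)^2=0$. Its singular fibres lie at $\kappa_1=0,\pm4,\infty$. These are the singular points of the genus zero Picard–Fuchs equation of [LWW], in the coordinate $1/P^\ell$. The point $o_X$ lies over their transition point $P^\ell=\infty$.

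## 5. Type III transitions

Let $S=E$ be the conic bundle of Theorem 0.3. It is deformation equivalent to $S^{\rm t}$, compatibly with $f$. We may take $e_i$ and $f-e_i$ to be the components of its singular fibres. A superscript $(j)$ denotes the part of a series with $f\cdot\beta=j$.

**Proposition 5.1.** *Let $N\ge3$, and let $V$ be as in Proposition 1.4. Under $Q^\beta\mapsto Q^{\deg\beta}$, the series $A_n^{(j)}/A_0^{(0)}$ becomes a rational function. It is regular at $Q=1$, with value*
$$\sum_{S\cdot b=n,\ f\cdot b=j}Z^V_b(\mathrm{pt}^{\otimes n}).$$

*Proof.* *Step 1: inverting Proposition 2.1.* Use the one-row partitions, and write $\Phi_{(r)}=\sum_nc_{r,n}A_n$.

Both $A_n^{(j)}$ and $\Phi_{(r)}^{(j)}$ have degrees bounded below and finitely many terms in each degree. For $A_n$ this holds because $-K_S$ is relatively ample. For $\Phi_{(r)}$ it follows from (2.1). Degrees on $\mathrm{NE}(S^{\rm t})$ are also bounded below when $f\cdot\beta$ is fixed. So, for fixed $r$ and $j$, only finitely many $c_{r,n}^{(j)}$ are nonzero.

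The series $A_n^{(0)}$ is $1$ plus terms of positive degree. Compare the terms with $f\cdot\beta=j$ and $\deg\beta=r-n$. Induction on $j$, and descending induction on $n$, shows that each $c^{(j)}_{r,n}$ is a polynomial.

The matrix $(c^{(0)}_{r,n})$ is triangular, with nonzero constants on the diagonal. In particular $A_0^{(0)}=\omega(\varnothing,\varnothing)$. Inverting the matrix $(c_{r,n})$ gives
$$\frac{A_n}{A_0^{(0)}}=\sum_rc'_{n,r}\sum_{\lambda,\mu}\frac{\omega(\lambda,\mu)}{\omega(\varnothing,\varnothing)}\,s_{(r)}[\mathsf p].\tag{5.1}$$
For each value of $f\cdot\beta$ this is a finite sum, and the $c'^{\,(j)}_{n,r}$ are polynomials. Let $\Xi_n$ be the part of (5.1) with $\lambda=\mu=\varnothing$. Each $\Xi_n^{(j)}$ is a polynomial.

*Step 2: the limit $Q\to1$.* Use the sets $J_\alpha$ and the product $D_{12}$ of §2.2 with $k=0$. Up to a monomial, $\omega(\lambda,\mu)/\omega(\varnothing,\varnothing)$ equals
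$$D_{12}\prod_{\square\in\lambda}\frac{\prod_i(1-Q^{e_i}q^{c(\square)})}{(1-Q^fq^{c(\square)})^2}\prod_{\square\in\mu}\frac{\prod_i(1-Q^{f-e_i}q^{c(\square)})}{(1-Q^fq^{c(\square)})^2}.\tag{5.2}$$
Put $Q^{e_i}=Q$ and $Q^f=Q^2$. The factor $D_{12}$ is regular at $Q=1$, because $j+j'=0$ forces $\epsilon_j\epsilon_{j'}=-1$. Each box of content zero contributes a zero of order $N-2\ge1$. The other boxes contribute units at $Q=1$.

So $A_n^{(j)}/A_0^{(0)}$ becomes rational and regular at $Q=1$, and all terms with $(\lambda,\mu)\neq(\varnothing,\varnothing)$ vanish there. Its value is the sum of the coefficients of $\Xi_n^{(j)}$.

*Step 3: the smoothing.* Take $e=e_1$ and $e'=f-e_2$, and now set only $Q^e=Q^{e'}=1$. The expression (5.2) then vanishes identically unless $\lambda=\mu=\varnothing$. By Proposition 1.2,
$$A_n(V_{e,e'})\big/A_0(V_{e,e'})^{(0)}=\Xi_n\big|_{Q^e=Q^{e'}=1}.$$
The denominator is the contribution of the classes contracted in Proposition 1.4. By (S), the sum of the coefficients of $\Xi_n^{(j)}$ is the stated invariant of $V$. ∎

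*Proof of Theorem 0.3.* Since $K_Y|_E$ is trivial, $N_{E/Y}=K_E$. The two normal bundles along the double locus of a semistable degeneration are dual, so $N_{E/V}=-K_E$. Thus Propositions 1.4 and 5.1 apply to $V$. The insertions restrict to zero on $C$, and hence on $V$ and on $Y_E$.

Apply Lemma 1.1 to $Y\rightsquigarrow Y\cup_EY_E$ and to $X\rightsquigarrow Y\cup_EV$. We obtain finite sums with the same coefficients $c_{n,j}\in\Bbbk$:
$$Z^Y_{\bar\beta}(\gamma)=\sum_{n,j}c_{n,j}\,Q^{-n}A_n^{(j)}\Big|_{Q^\beta=Q^{\deg\beta}},\qquad Z^X_{\bar\beta}(\gamma)=\sum_{n,j}c_{n,j}\sum_{S\cdot b=n,\ f\cdot b=j}Z^V_b(\mathrm{pt}^{\otimes n}).$$
Here $c_{n,j}$ collects the classes of $Y$ over $\bar\beta-j[C]$. As in §4.2, $Z^Y_0$ is the specialization of $A_0^{(0)}$. Proposition 5.1 now gives the theorem. ∎
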